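# The small index property for reducts of finitely homogeneous Ramsey structures

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G$ be the automorphism group of a first-order reduct of a countable homogeneous Ramsey structure in a finite relational language. We prove that every subgroup of $G$ of index less than $2^{\aleph_0}$ is open, that every homomorphism from $G$ to a separable group is continuous, and that $G$ has uncountable strong cofinality. This covers the random tournament, the ordered random graph, the random permutation and all homogeneous directed graphs. The proof is a group version of the packing argument used by Péresse and Dolinka for endomorphism monoids.

## 1. Introduction

A countable structure has the *small index property* if every subgroup of its automorphism group of index less than $2^{\aleph_0}$ is open. For an $\omega$-categorical structure, this implies that the abstract group determines the structure up to bi-interpretability. It is a long-standing problem to decide which *finitely homogeneous* structures (those homogeneous in a finite relational language) have the property; see [Mac, §5.2] and [MP]. The case of the random tournament is recorded as open in [Las].

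### Previous results

The property holds for a pure set [DNT] and for $(\mathbb Q,<)$ [Tru]. Rosendal and Solecki [RS] proved automatic continuity for $\operatorname{Aut}(\mathbb Q,<)$.

The main general method is that of ample generics [HHLS, KR]. It applies to $\omega$-stable $\omega$-categorical structures and the random graph [HHLS], to Henson graphs and digraphs [Her], and to all free homogeneous structures in finite relational languages [SS]. It fails already for $(\mathbb Q,<)$.

A recent preprint of Lupini [Lup], on small index, automatic continuity and strong boundedness, settles the case of the random poset. We rely on [XY] for the statement of its small index theorem. None of these results is used below.

### Results

Call a permutation group on a countably infinite set $M$ an **FR group** if it is the automorphism group of a finitely homogeneous structure whose age has the Ramsey property for embeddings. The closed subgroups of $\operatorname{Sym}(M)$ that contain an FR group are exactly the automorphism groups of first-order reducts of such structures.

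**Theorem 1.** *Let $G\le\operatorname{Sym}(M)$ be closed and contain an FR group.*

1. *If $W=W^{-1}\subseteq G$ and fewer than $2^{\aleph_0}$ left translates of $W$ cover $G$, then $W^{176}$ is a neighbourhood of $1$.*
2. *Every subgroup of index less than $2^{\aleph_0}$ is open.*
3. *Every homomorphism from $G$ to a separable topological group is continuous.*
4. *If $G$ is the union of sets $W_0\subseteq W_1\subseteq\cdots$ with $W_n^2\subseteq W_{n+1}$, then $G=W_n$ for some $n$. Thus $G$ has uncountable cofinality and the Bergman property.*

Known Ramsey theorems (see [HK]) show that Theorem 1 applies to the following structures and all their first-order reducts:

* The generically ordered limit of any free amalgamation class in a finite relational language [NR], for example the ordered random graph.
* The random tournament. It is defined in the ordered random graph by putting $x\to y$ when $x\ne y$ and $(x<y\Leftrightarrow E(x,y))$.
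* Every countably infinite homogeneous directed graph [JLNW].
* The random permutation [BF], and the random poset with a generic linear extension.

To our knowledge, Theorem 1 is new already for the random tournament, the ordered random graph and the random permutation.

**Corollary.** *Let $\mathbf M$ be a first-order reduct of a finitely homogeneous Ramsey structure. If $\mathbf N$ is countable and $\omega$-categorical and $\operatorname{Aut}(\mathbf M)\cong\operatorname{Aut}(\mathbf N)$ as abstract groups, then $\mathbf M$ and $\mathbf N$ are bi-interpretable.*

Indeed, the isomorphism is continuous by (3), hence a homeomorphism by the open mapping theorem, and [AZ] applies.

Finiteness of the language cannot be weakened to $\omega$-categoricity. The Cherlin–Hrushovski structure (see [MP]) becomes an $\omega$-categorical Ramsey structure after naming its equivalence classes and adding a generic order. Its group maps onto $(\mathbb Z/2)^{\mathbb N}$ and has non-open subgroups of index 2. We make no claim about finitely homogeneous structures that have no finitely homogeneous Ramsey expansion.

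Theorem 1 follows from a packing theorem. Let $S=2^{\mathbb N}$, let $C(S,G)$ be the group of continuous maps $S\to G$, and identify $G$ with the constant maps.

**Theorem 2.** *For $G$ as in Theorem 1, there are an open subgroup $V\le G$ and $c_1,\dots,c_{44}\in C(S,G)$ such that*
$$C(S,V)\subseteq G\,c_1\,G\,c_2\cdots G\,c_{44}\,G .$$

### Sources of the method

Dolinka [Dol], following Péresse, writes an arbitrary sequence of endomorphisms as $f_n=g_3g_2^ng_1$. The maps $g_2^ng_1$ send the structure onto independent copies of itself, and the single map $g_3$ performs $f_n$ on the $n$-th copy. We do this with automorphisms and finite pieces. The Ramsey property replaces the coproducts used there.

Our patterns adapt canonical functions [BPT] and stationary independence [TZ]. The use of Baire category to turn approximate factorizations into exact ones follows simplicity proofs such as [TZ]. Section 3 combines a pigeonhole argument on a Cantor set, as in [HHLS], with the crossing-sequence argument of complexity theory.

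## 2. Preliminaries

Maps are composed from right to left. The letters $A,B,D,E,F,X,Y$ denote finite subsets of $M$, and $G_A$ is the pointwise stabilizer of $A$ in $G$. We use three facts about an FR group $K=\operatorname{Aut}(\mathbf M)$.

**(F1)** For all $B,D$ and $k$ there is $F$ with the following property. For every $k$-colouring of the embeddings $B\to F$, there is an embedding $e:D\to F$ such that $e\iota$ has the same colour for all embeddings $\iota:B\to D$. This is the definition of the Ramsey property.

**(F2)** For a homogeneous structure, (F1) is equivalent to *extreme amenability* of $K$: every continuous action on a nonempty compact Hausdorff space has a fixed point [KPT]. Extreme amenability passes to finite products and to open subgroups [BPT]. Hence each $K_A$ is an FR group, as one sees by naming the points of $A$ with unary predicates. Conjugates of $K$ in $\operatorname{Sym}(M)$ are also FR groups.

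**(F3)** Each $K_B$ is oligomorphic, that is, it has finitely many orbits on each $M^n$. Let $r\ge2$ bound the arities of the language, and take finitely many sets $X_i$ and elements $g_i\in K_B$. Suppose that for all $Y_i\subseteq X_i$ with $\sum|Y_i|\le r$, some element of $K_B$ agrees with $g_i$ on $Y_i$ for every $i$. Then some element of $K_B$ agrees with $g_i$ on $X_i$ for every $i$. This holds because $\mathrm{id}_B\cup\bigcup_i g_i|_{X_i}$ is a partial isomorphism.

For closed $G\le \operatorname{Sym}(M)$, the group $\Gamma=C(S,G)$ is Polish in the compact-open topology. The open subgroups $\Gamma_A=C(S,G_A)$ form a neighbourhood basis of $1$, and the locally constant maps are dense.

**Lemma 3.** *Let $P,Q$ be nonempty Polish spaces and let $w:P\times Q\to\Gamma$ be continuous. Suppose that the map $\hat w(p,x)=(p,w(p,x))$ sends every nonempty open set to a somewhere dense subset of $P\times\Gamma$. Then for some $p\in P$, the set $\Phi=w(p,Q)$ is such that $\Phi^{-1}\Phi$ is a neighbourhood of $1$.*

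*Proof.* Preimages under $\hat w$ of closed nowhere dense sets are nowhere dense, so the image of $\hat w$ is nonmeagre. It is analytic and therefore has the Baire property. By the Kuratowski–Ulam theorem, some section $\Phi$ is nonmeagre. This section is analytic, so Pettis's theorem applies. See [Kec, 8.41, 9.9, 21.6]. ∎

## 3. Theorem 2 implies Theorem 1

Let $(h_n)$ be any sequence in $V$ tending to $1$. For distinct $\alpha,\beta\in S$, let $\Delta(\alpha,\beta)$ be the first coordinate where they differ. For each $\beta$, define $h^\beta\in C(S,V)$ by
$$h^\beta(\beta)=1,\qquad h^\beta(\alpha)=h_{\Delta(\alpha,\beta)}\quad(\alpha\neq\beta).$$
By Theorem 2, write $h^\beta=g_0^\beta c_1g_1^\beta\cdots c_{44}g_{44}^\beta$. Let $x_1^\beta,\dots,x_{89}^\beta$ be the list
$$g_0^\beta,\ c_1(\beta),\ g_1^\beta,\ \dots,\ c_{44}(\beta),\ g_{44}^\beta,$$
and put $p_j^\beta=x_{j+1}^\beta\cdots x_{89}^\beta$. Then $p_0^\beta=p_{89}^\beta=1$ and $x_j^\beta=p_{j-1}^\beta(p_j^\beta)^{-1}$.

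For $\alpha\ne\beta$, put $\gamma_j=\beta$ for odd $j$ and $\gamma_j=\alpha$ for even $j$. Evaluating $h^\beta$ at $\alpha$ gives
$$h_{\Delta(\alpha,\beta)}=\prod_{j=1}^{89}x_j^{\gamma_j}=\prod_{j=1}^{88}(p_j^{\gamma_j})^{-1}p_j^{\gamma_{j+1}}.\tag{3.1}$$

**(1)** If the conclusion fails, choose all $h_n$ outside $W^{176}$. For each $\beta$ and $j$, choose one of the given translates of $W$ containing $p_j^\beta$. There are fewer than $2^{\aleph_0}$ possible lists of translates, so some distinct $\alpha,\beta$ have the same list. Each factor on the right of (3.1) then lies in $W^2$, a contradiction.

**(2)** Apply (1) to the subgroup.

**(3)** Let $\pi:G\to H$ be a homomorphism with $H$ separable, and let $U$ be a neighbourhood of $1$ in $H$. Choose a symmetric open $U_0\ni1$ with $U_0^{352}\subseteq U$. Countably many left translates of $U_0$ cover $H$, so countably many left translates of $W=\pi^{-1}(U_0^2)$ cover $G$. By (1), $\pi^{-1}(U)$ is a neighbourhood of $1$. This deduction is from [RS].

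**(4)** Suppose that no $W_n$ is a neighbourhood of $1$, and choose $h_n\notin W_n$. For some $t$, infinitely many $\beta$ have all $x_j^\beta$ in $W_t$. Two of them satisfy $n=\Delta(\alpha,\beta)\ge t+88$. Then (3.1) gives $h_n\in W_t^{89}\subseteq W_n$, a contradiction.

So some $W_n$ contains a subgroup $G_A$. As $G$ is oligomorphic, it is a finite union of double cosets $G_AgG_A$. Hence $G=W_{n'}$ for some $n'$. ∎

## 4. Patterns

In this section and the next, $G$ is itself an FR group and $r$ is as in (F3).

An **$s$-pattern over $B$** is a set $\Pi$ of $s$-tuples of finite subsets of $M$ with the following properties.

* **(P1)** $\Pi$ is invariant under the diagonal action of $G_B$. If $(X_i)_i\in\Pi$ and $Y_i\subseteq X_i\cup B$, then $(Y_i)_i\in\Pi$.
* **(P2)** For all $X_1,\dots,X_s$ there are $g_i\in G_B$ with $(g_iX_i)_i\in\Pi$.
* **(P3)** If $(X_i)_i$ and $(g_iX_i)_i$ belong to $\Pi$, where $g_i\in G_B$, then a single $g\in G_B$ agrees with $g_i$ on $X_i$ for every $i$.

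Property (P3) plays the role of the universal property of a coproduct. By (P1), any one of the $g_i$ in (P2) may be taken to be $1$.

**Lemma 4.** *For all $B$ and $s\ge1$, the set of $s$-patterns over $B$ is nonempty and finite.*

*Proof.* For $\bar X=(X_1,\dots,X_s)$, consider the tuples of maps $(g_i|_{X_i})_i$ with $g_i\in G_B$. They fall into finitely many orbits under simultaneous postcomposition by $G_B$. Take the inverse limit of these finite sets of orbits under restriction. It is a nonempty compact space, on which $(G_B)^s$ acts continuously by precomposition with inverses. By (F2) there is a fixed point $(o_{\bar X})_{\bar X}$.

Put $\bar X\in\Pi$ if the tuple of inclusion maps belongs to $o_{\bar X}$. Since the point is fixed,
$$(g_iX_i)_i\in\Pi\iff(g_i|_{X_i})_i\in o_{\bar X}\qquad(g_i\in G_B).$$
This gives invariance, (P2) and (P3). The rest of (P1) holds because the orbits are coherent under restriction and all the $g_i$ fix $B$.

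For finiteness, suppose that $\Pi$ and $\Pi'$ contain the same tuples of sets of size at most $r$. Let $(X_i)_i\in\Pi$, and choose $g_i\in G_B$ with $(g_iX_i)_i\in\Pi'$. If $Y_i\subseteq X_i$ and $|Y_i|\le r$, then both $(Y_i)_i$ and $(g_iY_i)_i$ lie in $\Pi$. By (P3) and (F3), a single element of $G_B$ agrees with $g_i$ on $X_i$ for every $i$. Hence $(X_i)_i\in\Pi'$, and by symmetry $\Pi=\Pi'$. Finally, $G_B$ has only finitely many orbits on $s$-tuples of sets of size at most $r$. ∎

We write a 2-pattern over $F$ as a relation $X\perp_FY$. No compatibility between patterns over different sets is assumed. Every 2-pattern has the following extension property:
$$\text{if }X\perp_FE\text{ and }F\subseteq E\subseteq E',\text{ then }kX\perp_FE'\text{ for some }k\in G_E.\tag{4.1}$$
To see this, choose $g\in G_F$ with $gX\perp_FE'$ and apply (P3) to $(X,E)$ and $(gX,E)$.

For $g\in G$, write $X\perp_F^gY$ for $g^{-1}X\perp_Fg^{-1}Y$. This is a 2-pattern over $gF$, and it depends only on $g|_F$.

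Fix $B$ and a 2-pattern $\perp_B$ over it. Suppose we are given $F$, a 2-pattern $\perp_F$, an embedding $\iota:B\to F$, and an $s$-pattern $\Pi$ over $B$. Define $T_\iota\Pi$ to be the set of tuples
$$(Y_2,\dots,Y_s,X_1,\dots,X_r)$$
for which there is a *witness* $g\in G$ with $g\iota=\mathrm{id}_B$ and

* **(a)** $(gF,Y_2,\dots,Y_s)\in\Pi$;
* **(b)** $X_i\perp_B gF$ for every $i$;
* **(c)** $X_i\perp_F^g\ (Y_2\cup\dots\cup Y_s\cup X_1\cup\dots\cup X_{i-1})$ for every $i$.

**Lemma 5.** *$T_\iota\Pi$ is an $(s-1+r)$-pattern over $B$.*

*Proof.* Every witness satisfies $B\subseteq gF$, so (P1) follows from (P1) for the three patterns involved.

For (P2), start with any $g$ such that $g\iota=\mathrm{id}_B$. Move $gF$ and the $Y_j$ by elements of $G_B$ to obtain (a), changing $g$ accordingly. Then treat $i=1,\dots,r$ in turn. First move $X_i$ by an element of $G_B$ to obtain (b). Then move it by an element of $G_{gF}$ to obtain (c). The second move preserves (b).

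For (P3), let $g$ witness $((Y_j)_j,(X_i)_i)$ and let $g'$ witness $((y_jY_j)_j,(x_iX_i)_i)$, where $y_j,x_i\in G_B$. We may apply elements of $G_B$ to the whole second configuration. Since $g'g^{-1}\in G_B$, (P3) for $\Pi$ lets us assume that $g'|_F=g|_F$ and that each $y_j$ is the identity on $Y_j$.

Suppose inductively that $x_l$ is the identity on $X_l$ for all $l<i$. By (b) and (P3) for $\perp_B$, the map $x_i$ agrees on $X_i$ with an element of $G_{gF}$. By (c) and (P3) for $\perp_F^g$, that element can be chosen to fix pointwise all $Y_j$ and all $X_l$ with $l<i$. Apply its inverse to the second configuration. After $r$ steps all the maps are identities on their sets, as required. ∎

**Lemma 6.** *Given $D\supseteq B$ and $m\geq1$, there are $F\supseteq D$, a 2-pattern $\perp_F$, and patterns $\Pi_0,\dots,\Pi_m$ over $B$, where $\Pi_j$ has $m-j+jr$ coordinates, such that*
$$T_\iota\Pi_{j-1}=\Pi_j\quad\text{for all }1\le j\le m\text{ and all embeddings }\iota:B\to D.$$

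*Proof.* Let $k$ be the number of functions from the patterns over $B$ with at most $mr$ coordinates to those with at most $mr+r$ coordinates. It is finite by Lemma 4. Take $F$ from (F1) for $B,D,k$, and choose any $\perp_F$. Colour each embedding $\iota:B\to F$ by the function $T_\iota$, and obtain $e:D\to F$.

For $\gamma\in G$, replacing $(F,\perp_F,\iota)$ by $(\gamma F,\perp_F^\gamma,\gamma\iota)$ does not change $T_\iota$. By homogeneity, we may therefore assume that $e$ is an inclusion. Now take any $m$-pattern $\Pi_0$ and apply the common function $T_\iota$ repeatedly. ∎

## 5. Packing in an FR group

**Proposition 7.** *If $G$ is an FR group, there are $c_1,\dots,c_8\in\Gamma=C(S,G)$ such that $Gc_1G\cdots c_8G$ is a neighbourhood of $1$ in $\Gamma$.*

*Proof.* We apply Lemma 3 to
$$w=(a_2u_2a_1u_1)^{-1}\,g\,(b_2v_2b_1v_1),$$
where $(a_1,a_2,b_1,b_2)\in P=\Gamma^4$ and $(u_1,u_2,v_1,v_2,g)\in Q=G^5$. The word has four nonconstant letters, so Lemma 3 gives the proposition once its hypothesis is verified.

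**Set-up.** Let $O\subseteq P\times Q$ be open and nonempty, and mark the coordinates of one of its points by a superscript $0$. The constants $u_i^0,v_i^0,g^0$ can be absorbed into the $a_i,b_i$ by translations of $P$ and $Q$ that preserve $w$. So we may assume that they all equal $1$. We may also assume that the $a_i^0,b_i^0$ are constant on each cell of a partition of $S$ into nonempty clopen sets $S_1,\dots,S_m$.

Choose $A$ so that $O$ contains every point with $a_i\in a_i^0\Gamma_A$, $b_i\in b_i^0\Gamma_A$ and all five constants in $G_A$.

Let $z=(z_1,z_2)$ stand for either $a^0=(a_1^0,a_2^0)$ or $b^0=(b_1^0,b_2^0)$. Write $z_{ij}$ for the value of $z_i$ on $S_j$, and put $t_j=z_{2j}z_{1j}$. Choose $B$ and then $D$ so that, for both choices of $z$ and all $j$,
$$B\supseteq A\cup z_{2j}A\cup t_jA,\qquad D\supseteq B\cup z_{2j}^{-1}B\cup t_j^{-1}B.$$
Fix $\perp_B$, and take $F,\perp_F,\Pi_0,\dots,\Pi_m$ from Lemma 6. Then
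$$G_F\le z_{2j}^{-1}G_Bz_{2j}\le G_A,\qquad G_F\le t_j^{-1}G_Bt_j\le G_A.\tag{5.1}$$

**Claim.** *There is a nonempty open set $O_z\subseteq z_1\Gamma_A\times z_2\Gamma_A$ with the following property. Partition each $S_j$ into nonempty clopen cells $S_{j1},\dots,S_{jN}$, where $N\ge r$. Let $(d_1,d_2)\in O_z$ be constant on these cells, and let $X$ and $E\supseteq F$ be finite. Then there are $v_1,v_2\in G_F$ and $d_2'\in d_2\Gamma_E$, constant on the cells, such that the values $p_{jn}$ of $d_2'v_2d_1v_1$ satisfy:*

* **(i)** *$p_{jn}\in G_Bt_j$;*
* **(ii)** *for every $r$-element set $I\subseteq\{1,\dots,N\}$, the tuple $(p_{jn}X)_{j\le m,\,n\in I}$, in lexicographic order, belongs to $\Pi_m$.*

*Proof of the Claim.* By (P2), choose $e_j\in G_Bz_{2j}$ so that the sets $F_j=e_jF$ satisfy $(F_1,\dots,F_m)\in\Pi_0$. Note that $B\subseteq F_j$.

We next find $s_j\in G_Bt_j$ such that
$$\text{for every }X\text{ there is }v\in G_F\text{ with }s_jvX\perp_BF_j\text{ for all }j.\tag{5.2}$$
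Let $X^1\subseteq X^2\subseteq\cdots$ be finite sets with union $M$. Choose $s_j^l\in G_Bt_j$ with $s_j^lX^l\perp_BF_j$. Since $G_F$ is oligomorphic, we can pass to a subsequence so that the tuples of maps $((s_j^l)^{-1}|_{F_j})_{j\le m}$ all lie in one $G_F$-orbit. Put $s_j=s_j^1$. For each $l$ there is then $v\in G_F$ such that $s_jv(s_j^l)^{-1}$ fixes $F_j$ pointwise for all $j$. Hence $s_jvX^l\perp_BF_j$, which proves (5.2).

Let $O_z$ consist of the pairs $(d_1,d_2)$ with
$$d_1(S_j)\subseteq G_Fe_j^{-1}s_j,\qquad d_2(S_j)\subseteq e_jG_F\qquad(j\le m).$$
This set is open and nonempty. By (5.1),
$$e_jG_F\subseteq G_Bz_{2j}\subseteq z_{2j}G_A,\qquad G_Fe_j^{-1}s_j\subseteq z_{2j}^{-1}G_Bt_j\subseteq z_{1j}G_A,$$
so $O_z\subseteq z_1\Gamma_A\times z_2\Gamma_A$.

Now let $d_1,d_2,X,E$ be given, and write $d_{ijn}$ for the value of $d_i$ on $S_{jn}$. Take $v_1$ from (5.2). Choose $v_2\in G_F$ with
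$$v_2\Big(\bigcup_{j,n}d_{1jn}v_1X\Big)\perp_FE.$$
We choose $k_{jn}\in G_E$ in lexicographic order, and put
$$p_{jn}=d_{2jn}k_{jn}v_2d_{1jn}v_1,\qquad X_{jn}=p_{jn}X.$$
Let $Y_{jn}$ be the union of $F_1,\dots,F_m$ and all earlier sets $X_{j'n'}$. Apply (4.1) to $v_2d_{1jn}v_1X$, with $E'=E\cup d_{2jn}^{-1}Y_{jn}$. Since $d_{2jn}|_F=e_j|_F$, this gives $k_{jn}$ with
$$X_{jn}\perp_F^{e_j}Y_{jn}.\tag{5.3}$$
Let $d_2'$ take the value $d_{2jn}k_{jn}$ on $S_{jn}$.

We have $p_{jn}\in e_jG_Fe_j^{-1}s_jv_1=G_{F_j}s_jv_1$. Together with (5.1), this gives (i). Together with (5.2), it gives
$$X_{jn}\perp_BF_j.\tag{5.4}$$

Fix $I$. We show by induction on $j$ that
$$\big(F_{j+1},\dots,F_m,\ (X_{j'n})_{j'\le j,\,n\in I}\big)\in\Pi_j.$$
For $j=0$ this is the choice of the $e_j$. For the step from $j-1$ to $j$, use the embedding $\iota=z_{2j}^{-1}|_B:B\to D$ and the witness $e_j$. Conditions (a), (b) and (c) follow from the induction hypothesis, (5.4) and (5.3) respectively. So the tuple lies in $T_\iota\Pi_{j-1}=\Pi_j$. The case $j=m$ is (ii), and the Claim is proved.

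**The packing step.** Put $h^0=(a_2^0a_1^0)^{-1}b_2^0b_1^0$. We show that $\hat w(O)$ is dense in the open set
$$O_{a^0}\times O_{b^0}\times h^0\Gamma_F.$$
Take a locally constant point $(a_1,a_2,b_1,b_2,h)$ of this set, and a finite $E\supseteq F$. Since $S$ has no isolated points, there is a partition $(S_{jn})$ as in the Claim on whose cells all five maps are constant. Let $h_{jn}$ be the values of $h$, and put $X=E\cup\bigcup_{j,n}h_{jn}E$.

Apply the Claim to both pairs, obtaining
$$p=a_2'u_2a_1u_1,\qquad q=b_2'v_2b_1v_1.$$
Let $t_j$ now denote the value of $b_2^0b_1^0$ on $S_j$. By (i), the definition of $h^0$, and (5.1),
$$p_{jn}h_{jn}q_{jn}^{-1}\in G_B\,t_jG_Ft_j^{-1}\,G_B=G_B.$$
By (ii) and (P1), for every $r$-element $I$ both
$$(q_{jn}E)_{j\le m,\,n\in I}\quad\text{and}\quad(p_{jn}h_{jn}E)_{j\le m,\,n\in I}$$
belong to $\Pi_m$. Any $r$ points involve at most $r$ indices $n$. So (P3) and (F3) give a single $g\in G_B$ that agrees with $p_{jn}h_{jn}q_{jn}^{-1}$ on $q_{jn}E$ for all $j$ and $n$. This says that $p^{-1}gq\in h\Gamma_E$.

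The point $(a_1,a_2',b_1,b_2';u_1,u_2,v_1,v_2,g)$ lies in $O$. Each coordinate of its image under $\hat w$ lies in the same left $\Gamma_E$-coset as the corresponding coordinate of $(a_1,a_2,b_1,b_2,h)$. Since $E$ can be arbitrarily large, this proves density. ∎

## 6. Passing to closed supergroups

### Two compactifications

Let $V\le\operatorname{Sym}(M)$ be closed and let $K\le V$ be an FR group. Define
$$\Omega(K)=\varprojlim_X\ V_X\backslash V/K,\qquad R=\varprojlim_{X,A}\ V_X\backslash V/V_A.$$
These are inverse limits of finite sets, so they are compact. The space $R$ is the Roelcke compactification of $V$.

We write their points as decreasing families of double cosets, $\sigma=(\sigma[X])_X$ and $q=(q[X,A])_{X,A}$. Each $g\in V$ determines a point $[g]$ of either space, and $g\mapsto[g]$ is continuous with dense image. The group $V$ acts continuously on $\Omega(K)$, and on both sides of $R$, by
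$$(g\sigma)[X]=g\,\sigma[g^{-1}X],\qquad(gqg')[X,A]=g\,q[g^{-1}X,g'A]\,g'.$$

**Lemma 8.** *An oligomorphic subgroup of $V$ has only finitely many fixed points in $\Omega(K)$.*

*Proof.* Write $K=\operatorname{Aut}(\mathbf M)$ with $\mathbf M$ homogeneous in a finite relational language $L$. Associate to $\sigma$ the $L$-structure on $M$ that agrees on each $X$ with $g\mathbf M$, for $g\in\sigma[X]$. This map is equivariant. It is injective: if $g\mathbf M$ and $g'\mathbf M$ agree on $X$, then $g'\in V_XgK$ by homogeneity. An oligomorphic group preserves only finitely many $L$-structures on $M$. ∎

For $\sigma,\tau\in\Omega(K)$ and $q\in R$, write $\sigma\in q*\tau$ if
$$\sigma[X]\subseteq q[X,A]\,\tau[A]\tag{6.1}$$
for all $X,A$. For fixed $X,A$, condition (6.1) holds exactly when some $t\in q[X,A]$ and $g\in\tau[A]$ have $tg\in\sigma[X]$. It is therefore equivalent to
$$q[X,A]\subseteq\sigma[X]\,\tau[A]^{-1}.$$
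It is a clopen condition, and it becomes stronger as $X$ and $A$ grow. We use the following consequences.

* The relation $\sigma\in q*\tau$ is closed, and it implies $g\sigma\in(gqg'^{-1})*(g'\tau)$ for all $g,g'\in V$.
* Given $q$ and one of $\sigma,\tau$, the other can be chosen so that $\sigma\in q*\tau$. Indeed, any single condition (6.1) can be met by a point of the form $[g]$, and compactness applies.

**Lemma 9.** *Let $K_0\le V$ be an FR group. There is $\tau\in\Omega(K_0)$ with the following property. For every FR group $K_2\le V$, there are a left $K_2$-fixed point $q\in R$ and a nonempty open $U\subseteq V$ such that $U\subseteq q[X,A]\,\tau[A]$ for all $X,A$.*

*Proof.* The right $K_0$-fixed points of $R$ form a nonempty closed set that is invariant under the left action of $V$. Let $Z$ be a minimal nonempty closed left $V$-invariant subset of it.

For $(\sigma,q)\in\Omega(K_0)\times Z$, the set $\{\tau:\sigma\in q*\tau\}$ is nonempty, compact and $K_0$-invariant. So it contains a $K_0$-fixed point. By Lemma 8, finitely many of the closed $V$-invariant sets
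$$C_\tau=\{(\sigma,q)\in\Omega(K_0)\times Z:\sigma\in q*\tau\}$$
cover $\Omega(K_0)\times Z$. One of them contains a nonempty open box $O_1\times O_2$. Fix the corresponding $\tau$.

Given $K_2$, choose a left $K_2$-fixed point $q\in Z$. By minimality, $gq\in O_2$ for some $g\in V$. Put $U=\{h\in V:[gh]\in O_1\}$. For $h\in U$, invariance of $C_\tau$ gives $[h]\in q*\tau$, as required. ∎

**Lemma 10.** *Let $K_1,K_2\le V$ be FR groups and let $q\in R$ be left $K_2$-fixed. There are nonempty open $U_1,U_2\subseteq V$ such that*
$$q[X,A]\subseteq V_XK_2\,f_2V_A\,K_1\,f_1V_A$$
*for all $f_1\in U_1$, $f_2\in U_2$ and all $X,A$.*

*Proof.* Let $\Sigma$ be the finite set of $K_2$-fixed points of $\Omega(K_1)$. For a left $K_2$-fixed $q'\in R$ and $f\in V$, put
$$\Theta(q',f)=\{\sigma\in\Sigma:\sigma\in q'*[f^{-1}]\}.$$
This set is nonempty, because $q'*[f^{-1}]$ is a nonempty compact $K_2$-invariant subset of $\Omega(K_1)$.

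Choose $f$ with $|\Theta(q,f)|$ least. Each $\sigma\in\Sigma\setminus\Theta(q,f)$ violates some condition (6.1). As $\Sigma$ is finite, we can use the same set $A=A_0$ in all these violations. It follows that, for left $K_2$-fixed $q'$,
$$\Theta(q',f')\subseteq\Theta(q,f)\quad\text{if }f'\in fV_{A_0}\text{ and }q'[X,A_0]=q[X,A_0]\text{ for all }X.\tag{6.2}$$
Put $U_1=fV_{A_0}$. By minimality, $\Theta(q,f_1)=\Theta(q,f)$ for all $f_1\in U_1$.

In $\Omega(K_2)$, choose $\omega$ with $[1]\in q*\omega$, and choose $s$ with $s^{-1}\in\omega[A_0]$. Then $q[X,A_0]\subseteq V_XK_2sV_{A_0}$ for all $X$. Put $U_2=sV_{A_0}f^{-1}$.

Let $f_1\in U_1$ and $f_2\in U_2$. Since $f_2f\in sV_{A_0}$, each $q[X,A_0]$ meets $K_2f_2f$. Consider the points $q'$ in the closure of $\{[kf_2f]:k\in K_2\}\subseteq R$ that satisfy $q'[X,A_0]=q[X,A_0]$ for all $X$. By compactness they form a nonempty closed set. This set is left $K_2$-invariant because $q$ is left $K_2$-fixed. Let $q'$ be a left $K_2$-fixed point in it. Then
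$$q'[X,A']\subseteq V_XK_2f_2fV_{A'}\quad\text{for all }X,A'.$$

Pick $\sigma\in\Theta(q',f)$. Taking $A'=f^{-1}A$, we obtain
$$\sigma[X]\subseteq q'[X,A']f^{-1}K_1\subseteq V_XK_2f_2V_AK_1.$$
By (6.2), $\sigma\in\Theta(q,f)=\Theta(q,f_1)$, so $q[X,A]\subseteq\sigma[X]f_1V_A$. These two inclusions prove the lemma. ∎

### Proof of Theorem 2

Let $G$ be closed and contain an FR group $K$, and put $\Gamma=C(S,G)$. Apply Proposition 7 to $K$, and then replace $K$ by a suitable stabilizer $K_A$. We may thus assume that
$$C(S,K)\subseteq\Psi:=Gc_1G\cdots c_8G$$
for some $c_1,\dots,c_8\in\Gamma$. We apply Lemma 3 to
$$w=\ell_2b_2\ell_1b_1g\ell_0,$$
where $(b_1,b_2)\in P=\Gamma^2$ and $(\ell_0,\ell_1,\ell_2,g)\in Q=C(S,K)^3\times G$.

Let $O\subseteq P\times Q$ be open and nonempty. Choose a point of $O$, marked by superscripts $0$, whose coordinates are constant on the cells of a clopen partition $S_1,\dots,S_m$. By absorbing $g^0$ into $b_1$, we may assume that $g^0=1$. Put $x_1=b_1^0$ and $x_2=b_2^0\ell_1^0b_1^0$, and introduce new variables $f_i,k_i$ by
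$$b_1=x_1f_1,\qquad b_2=x_2f_2(\ell_1^0x_1)^{-1},$$
$$\ell_0=k_0\ell_0^0,\qquad\ell_i=\ell_i^0x_ik_ix_i^{-1}\quad(i=1,2).$$
The chosen point corresponds to $f_i=k_i=g=1$, and
$$w=\ell_2^0x_2\,(k_2f_2k_1f_1gk_0)\,\ell_0^0.$$

Let $V=G_D$, and let $x_{ij}$ be the value of $x_i$ on $S_j$. Put
$$K_0=K\cap V,\qquad K_{ij}=x_{ij}^{-1}Kx_{ij}\cap V\quad(i=1,2).$$
These are FR groups by (F2). Call a choice of variables *admissible* if $g\in V$, $f_1,f_2\in C(S,V)$, $k_0\in C(S,K_0)$, and $k_i(S_j)\subseteq K_{ij}$ for $i=1,2$ and all $j$. For an admissible choice, the $\ell_i$ take values in $K$. Fix $D$ large enough that every admissible choice gives a point of $O$.

It suffices to show that the triples
$$(f_1,\ f_2,\ k_2f_2k_1f_1gk_0)\tag{6.3}$$
arising from admissible choices are somewhere dense in $\Gamma^3$. Indeed, they differ from the corresponding points of $\hat w(O)$ by a fixed two-sided translation.

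Take $\tau$ from Lemma 9 for $K_0$. It does not depend on $j$. For each $j$, Lemma 9 for $K_{2j}$ gives a point $q_j$ and an open set $U_{0j}$. Lemma 10 for $K_{1j},K_{2j},q_j$ then gives open sets $U_{1j},U_{2j}$. Let $\mathcal U\subseteq\Gamma^3$ be the nonempty open set of triples that map each $S_j$ into $U_{1j}\times U_{2j}\times U_{0j}$.

Take a locally constant $(f_1,f_2,h)\in\mathcal U$ and finite sets $X,A$. Choose one element $g\in\tau[A]$. For every $\alpha\in S_j$, the two lemmas give
$$h(\alpha)\in q_j[X,A]\,gK_0\subseteq V_XK_{2j}\,f_2(\alpha)V_A\,K_{1j}\,f_1(\alpha)V_A\,g\,K_0.$$
Choose such a factorization on each cell of a clopen partition that refines $(S_j)$ and makes $f_1,f_2,h$ constant. This gives an admissible choice whose triple (6.3) lies in
$$f_1\Gamma_A\times f_2\Gamma_A\times\Gamma_Xh.$$
These sets form a neighbourhood basis of $(f_1,f_2,h)$. Hence the triples (6.3) are dense in $\mathcal U$.

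Lemma 3 now gives $b_1,b_2$ such that $\Phi^{-1}\Phi$ is a neighbourhood of $1$, where
$$\Phi=C(S,K)\,b_2\,C(S,K)\,b_1\,G\,C(S,K).$$
Since $C(S,K)$ is a group contained in $\Psi$, and $G\Psi G=\Psi$,
$$\Phi^{-1}\Phi\subseteq\Psi\,b_1^{-1}\,\Psi\,b_2^{-1}\,\Psi\,b_2\,\Psi\,b_1\,\Psi.$$
The right side has $5\cdot8+4=44$ nonconstant letters, and it contains $C(S,G_E)$ for some finite $E$. This proves Theorem 2, and with it Theorem 1. ∎
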